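\documentclass{amsart}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vQ}{\mathbf{Q}}
\newcommand{\vV}{\mathbf{V}}
\newcommand{\vI}{\mathbf{I}}
\newcommand{\vP}{\mathbf{P}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\Sz}{\mathcal{S}_0}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ar}{\mathbb{A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

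\begin{document}

\title[Line defects with arbitrary elastic constants]{Line defects in $\vQ$-tensor models of nematic liquid crystals with arbitrary elastic constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider three models for nematic liquid crystals in three dimensions: the Landau - de Gennes model with an arbitrary coercive and frame-indifferent elastic energy, the same model under a uniaxial constraint, and a finite element discretization of the latter. Let $\delta$ be the larger of the core size and the mesh size. We prove that the three energies, divided by $|\log\delta|$, $\Gamma$-converge to the same multiple of the length of the defect lines. The line tension is given by a cell formula in terms of the Oseen-Frank energy. It does not depend on the direction of the line, on the constraint, or on the mesh. We also show that the energy of local minimizers concentrates on disjoint straight segments, away from which they converge strongly to an Oseen-Frank minimizer. The proofs use no monotonicity formula, no maximum principle, no separation of the lines, and no acuteness of the mesh.
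\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Nematic liquid crystals are fluids whose rod-like molecules share a preferred axis but have no positional order. Since this axis has no orientation, it may turn by half a revolution along a closed loop. The loop then encloses a {\em line defect}, or disclination. These lines are the threads that give the nematic phase its name \cite{dGP}.

The Oseen-Frank model describes the axis by a director field, and has separate elastic constants for splay, twist and bend. It assigns infinite energy to line defects. The Landau - de Gennes model uses a traceless tensor field $\vQ$ instead, and gives each line a core of small size $\eps$. Borthagaray, Nochetto and Walker \cite{BNW} proposed to constrain $\vQ$ to be uniaxial, and designed a finite element method that captures half-integer lines. They proved its $\Gamma$-convergence as the mesh size $h$ tends to zero, for fixed $\eps$, for the one-constant energy, and on weakly acute meshes. We refer to \cite{BW} for comparisons with the unconstrained model, and to \cite{NWZ,NRY} for related methods for the Ericksen model.

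In real materials the elastic constants are unequal, and $\eps$ is often too small to be resolved by a mesh. This raises three questions. What do the defect lines look like when the constants are unequal? Does the uniaxial constraint change them? Does an under-resolved mesh change them?

For the one-constant Landau - de Gennes energy, Canevari \cite{Can} proved that the energy of minimizers concentrates on straight segments as $\eps\to0$, and Canevari and Orlandi \cite{CO} identified the $\Gamma$-limit as the length of a chain modulo two. These results extend the Ginzburg-Landau theory of \cite{LR,JS,ABO}. For unequal constants, the results we know of concern either the regime of bounded energy, in which there are no lines \cite{CL,FH}, or two-dimensional domains \cite{BPP}. In the related theory of dislocations, an anisotropic line tension is derived in \cite{CGO} under the hypothesis that the lines are dilute. Logarithmic limits of lattice energies with one elastic constant are studied in \cite{AC,BCS}.

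The one-constant theory rests on a sharp planar inequality, which is applied to cross sections after discarding the derivative along the line. With unequal constants this derivative cannot be discarded, because it enters through cross terms that have no sign. The optimal structure of a line is not known, and it need not be planar \cite{AD}. The monotonicity formula and the maximum principle are lost as well.

In this work we answer the three questions at leading order, for every coercive and frame-indifferent elastic energy. Let $\delta=\eps$ for the two continuous models and $\delta=\max\{\eps,h\}$ for the discrete one. We prove that the energies divided by $|\log\delta|$ have the same $\Gamma$-limit, namely a constant $\tau$ times the length of the defect lines (Theorem \ref{thm:gamma}). We then prove that the lines of local minimizers converge to disjoint straight segments, and that the minimizers converge elsewhere to a minimizer of the full Oseen-Frank energy (Theorem \ref{thm:min}). No relation between $h$ and $\eps$ is needed.

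The main new ingredient is the lower bound. We consider the least length of a cycle that approximates the defect lines to accuracy $\delta^a$; for a related use of the flat norm, see \cite{MV}. This length is monotone and bounded in $a$, and hence nearly constant on most short intervals of exponents. At the corresponding scales the lines must be straight and isolated. This allows us to pack disjoint copies of a three-dimensional cell problem around them, without knowing its solution. The other tools are adapted from earlier work: the ball construction \cite{Jer,San}, the projection method of \cite{HKL}, and the extension arguments of \cite{Luc,Can}.

The paper is organized as follows. Section \ref{sec:modeling} describes the continuous models. In Section \ref{sec:formulation} we define the defect lines of a tensor field and the line tension. Section \ref{sec:discrete} introduces the finite element energy. We prove $\Gamma$-convergence in Section \ref{sec:gamma}, and convergence of minimizers in Section \ref{sec:min}.

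\section{Modeling of nematic liquid crystals}\label{sec:modeling}

\subsection{Order Parameters}
Let $\Om\subset\R^3$ be a bounded open set, and let $\Sz$ be the space of symmetric traceless $3\times3$ matrices. The uniaxial states and the preferred states are
\[
\cU:=\Big\{s\big(\vn\otimes\vn-\tfrac13\vI\big):\ -\tfrac12\le s\le1,\ \vn\in\Sp^2\Big\},
\qquad
\cN:=\Big\{\vQ_*(\vn):=s_*\big(\vn\otimes\vn-\tfrac13\vI\big):\ \vn\in\Sp^2\Big\},
\]
where $s_*\in(0,1)$ is fixed. The set $\cN$ is a projective plane. We write $d(\vQ):=\dist(\vQ,\cN)$ and fix a small $d_0>0$ such that the nearest point projection $\pi$ onto $\cN$ is smooth on $\{d\le d_0\}$. A loop in this set is {\em even} if it is contractible there, and {\em odd} otherwise. Odd loops have length bounded from below.

An $H^1$ map from a ball into $\cN$ has the form $\vQ_*(\vn)$ with $\vn\in H^1$, and $\vn$ is unique up to a global sign \cite{BZ}. Consequently, any $\vV\in H^1_{\rm loc}(D;\cN)$ determines a double cover of $D$, on which $\vV=\vQ_*(\vn)$ and $\vn$ is {\em odd}, that is, it changes sign when the sheets are exchanged. We call $\vV$ {\em non-orientable} if this cover is nontrivial.

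\subsection{Continuum Energies}
We consider the energy
\begin{equation}\label{eqn:energy}
E[\vQ;A]:=\int_A e(\vQ)\,dx,\qquad e(\vQ):=W(\vQ,\nabla\vQ)+\eps^{-2}f(\vQ),
\end{equation}
under the following hypotheses.
\begin{enumerate}
\item[(W)] $W(\vQ,\cdot)$ is a quadratic form that depends continuously on $\vQ$, and $c|\nabla\vQ|^2\le W(\vQ,\nabla\vQ)\le C|\nabla\vQ|^2$. It is frame indifferent: for $O\in SO(3)$, the field $O\vQ(O^Tx)O^T$ has the same elastic energy on $OA$ as $\vQ$ has on $A$.
\item[(f)] $f$ is continuous and rotation invariant, $f\ge c\,d^2$ on $\Sz$, and $f\le C\,d^2$ near $\cN$.
\end{enumerate}
The admissible fields are those in $H^1(\Om;\cQ)$, where $\cQ=\Sz$ for the {\em Landau - de Gennes model} and $\cQ=\cU$ for the {\em uniaxially constrained model}. On $\cU$, the potential is a function $\psi(s)$ comparable to $(s-s_*)^2$. The restriction of $W$ to $\cN$-valued fields is the {\em Oseen-Frank energy} of the material.

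\begin{remark}[examples]
Hypothesis (f) holds for the usual quartic potential in the nematic phase, normalized to have minimum zero. Hypothesis (W) holds for
\[
W=\tfrac12\big(L_1|\nabla\vQ|^2+L_2|\nabla\cdot\vQ|^2+L_3\,\partial_jQ_{ik}\partial_kQ_{ij}\big)
\]
in the whole range $-L_1<L_3<2L_1$, $L_1+\frac53L_2+\frac16L_3>0$; see \cite{DG}. The dependence on $\vQ$ allows for three distinct Frank constants. For the constrained model and its discretization, (W) is only needed on the convex hull of $\cU$, so that cubic elastic terms are admissible as long as $W$ is positive definite there.
\end{remark}

\section{Mathematical formulation}\label{sec:formulation}

Throughout, $\delta\to0$ along a sequence, which we omit from the notation. In the continuous models $\delta=\eps$. We set
\[
L:=|\log\delta|,\qquad g(\vQ):=|\nabla\vQ|^2+\delta^{-2}d(\vQ)^2,\qquad
\cE[\vQ;A]:=\int_A W(\vQ,\nabla\vQ)+\delta^{-2}f(\vQ)\,dx.
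\]
The symbol $\lesssim$ hides constants that are independent of $\eps$ and $h$.

\subsection{Chains Modulo Two}
A {\em polygon} is a finite sum of segments or half-lines with coefficients in $\mathbb{Z}_2$. Its boundary consists of the points that are endpoints of an odd number of sides. It is a {\em cycle in} an open set $U$ if its boundary does not meet $U$. We denote its length in $U$ by $|P|(U)$, and put
\[
\Ar_U(P):=\inf\big\{\cH^2(\Sigma):\ \Sigma\text{ is a polyhedral surface and }\partial\Sigma=P\text{ in }U\big\}.
\]
Limits of polygons are flat chains modulo two, and $P\to S$ always means local convergence in the flat norm. We use the following standard facts \cite{Fl}, \cite[Section 4.2]{Fed}.
\begin{enumerate}
\item[(F1)] A sequence of cycles in $U$ of bounded length has a subsequence that converges to a cycle $S$ in $U$. The limit is a rectifiable set, and length in open sets is lower semicontinuous. If $\Ar_U(P+P')\to0$, then $P$ and $P'$ have the same limits in $U$.
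\item[(F2)] A chain of finite length with finite boundary $X$ is a sum of arcs joining the points of $X$ in pairs and of countably many closed curves. Their lengths add up to the length of the chain.
\item[(F3)] If $S$ is a cycle of finite length in a convex set $D\ni0$, its restriction to $sD$ has finite boundary for almost every $s\in(0,1)$.
\end{enumerate}
We let $\ell(X)$ be the least total length of segments joining the points of $X$ in pairs. By (F2), no chain with boundary $X$ is shorter.

We shall also need an elementary {\em reconnection}. Let the segments $[x-a\mathbf{e},x+a\mathbf{e}]$ and $[y-a\mathbf{f},y+a\mathbf{f}]$ have length $2a$, and orient them so that $\mathbf{e}\cdot\mathbf{f}\ge0$. The segments $[x\pm a\mathbf{e},y\pm a\mathbf{f}]$ have the same four endpoints, and
\begin{equation}\label{eqn:reconnect}
|x-y|\le a/20\quad\Longrightarrow\quad\text{their total length is at most }2\sqrt2\,a+2|x-y|\le3a.
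\end{equation}

\subsection{The Defect Polygon}
We detect lines by a rule that is common in simulations \cite{ZGG}. Given $\vQ\in H^1(\Om;\Sz)$ and a vertex $v$ of the lattice $\delta\mathbb{Z}^3$, let $\vQ_v$ be the mean of $\vQ$ on the cube of side $\delta$ centered at $v$. Let $\vn_v$ be a unit eigenvector for the largest eigenvalue of $\vQ_v$. An edge $[v,v']$ is {\em flipped} if $\vn_v\cdot\vn_{v'}<0$. Let $\Sigma(\vQ)$ be the sum of the faces of the dual lattice that cross flipped edges. The {\em defect polygon} is
\[
\Gamma(\vQ):=\partial\Sigma(\vQ).
\]
It pierces the lattice faces having an odd number of flipped edges, and it is a cycle in any $U\Subset\Om$ if $\delta$ is small.

For a lattice cube $q$, let $\hat q$ be the concentric cube of side $2\delta$. We call $q$ {\em good} if $\int_{\hat q}g(\vQ)\le c_0\delta$, with $c_0$ small and fixed, and {\em bad} otherwise. Let $\widetilde\vQ$ be the trilinear interpolant of the values $\vQ_v$. By Poincar\'e's inequality, for all vertices $v,v'$ of $q$,
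\begin{equation}\label{eqn:poincare}
|\vQ_v-\vQ_{v'}|^2+d(\vQ_v)^2+\delta^2\sup_qg(\widetilde\vQ)+\delta^{-3}\int_q|\widetilde\vQ-\vQ|^2\lesssim\delta^{-1}\int_{\hat q}g(\vQ).
\end{equation}

\begin{lemma}[defect polygon]\label{lem:polygon}
Let $U\Subset\Om$ and $\int_\Om g(\vQ)\lesssim L$.
\begin{enumerate}[(a)]
\item There are $O(L/\delta)$ bad cubes, and $\Gamma(\vQ)$ lies in their union. In particular, $|\Gamma(\vQ)|(U)\lesssim L$.
\item Let a loop run through good cubes and bound a surface in $U$ that is transversal to $\Gamma(\vQ)$. Then $\widetilde\vQ$ is odd on the loop if and only if $\Gamma(\vQ)$ crosses the surface an odd number of times.
\item If $\int_\Om g(\vQ')\lesssim L$ and $\int_\Om|\vQ-\vQ'|^2\lesssim\delta^2L$, then $\Ar_U(\Gamma(\vQ)+\Gamma(\vQ'))\lesssim\delta L$, for any choice of eigenvectors.
\end{enumerate}
\end{lemma}
\begin{proof}
On a good cube, \eqref{eqn:poincare} shows that the eight vectors $\vn_v$ are nearly equal up to sign. Hence each face has an even number of flipped edges, and (a) follows. For (b), we deform the loop within the good cubes to a lattice path. Along this path $\widetilde\vQ$ is odd exactly when the number of flipped edges is odd, and this number counts the crossings with $\Sigma(\vQ)$.

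For (c), call $q$ exceptional if it is bad for $\vQ$ or for $\vQ'$, or if $\int_{\hat q}|\vQ-\vQ'|^2>c_0\delta^3$. There are $O(L/\delta)$ such cubes. At the vertices of the other cubes, $\vn'_v$ is close to $\pm\vn_v$. Let $Y$ be the sum of the dual cubes of the vertices with $\vn_v\cdot\vn_v'<0$. The surface $\Sigma(\vQ)+\Sigma(\vQ')+\partial Y$ crosses only edges of exceptional cubes. Its area is thus $O(\delta L)$, and its boundary is $\Gamma(\vQ)+\Gamma(\vQ')$.
\end{proof}

\subsection{The Line Tension}
We write $x=(x',z)\in\R^2\times\R$. For $R>1$ and $H\ge1$, we define the {\em cell} and its energy by
\[
K(R,H):=\{1<|x'|<R,\ 0<z<H\},\qquad
m(R,H):=\inf_{\vV}\int_{K(R,H)}W(\vV,\nabla\vV)\,dx.
\]
The infimum is over all non-orientable $\vV\in H^1(K(R,H);\cN)$, with no boundary condition. The {\em line tension} is
\begin{equation}\label{eqn:tau}
\tau:=\sup_{R>1,\ H\ge1}\frac{m(R,H)}{H\log(2R)}.
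\end{equation}
It depends only on the Oseen-Frank energy. A non-orientable field is odd on almost every horizontal circle around the axis, whence $\tau>0$. Testing with the {\em wedge} $\vQ_*(\cos\frac\theta2,\sin\frac\theta2,0)$, where $\theta$ is the polar angle of $x'$, gives $\tau<\infty$.

A {\em copy of the cell at scale $r$} is its image under a rotation, a translation and a dilation by $r$. In view of (W), the least elastic energy of a non-orientable field on such a copy is $r\,m(R,H)$.

\begin{remark}[size of $\tau$]
If $W=\frac12(L_1|\nabla\vQ|^2+L_2|\nabla\cdot\vQ|^2)$ with $L_2\ge0$, then
\[
\frac\pi2s_*^2L_1\le\tau\le\frac\pi2s_*^2\Big(L_1+\frac{L_2}4\Big).
\]
The lower bound holds because the director travels a distance at least $\pi$ along an odd loop. The upper bound comes from the director $(\cos\frac\theta2,0,\sin\frac\theta2)$. For $L_2=0$ we recover the constant of \cite{Can}. The wedge has tension $\frac\pi2s_*^2(L_1+L_2/2)$, so it is not optimal for any $L_2>0$.
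\end{remark}

\section{Discretization}\label{sec:discrete}

Let $\Om$ be a polyhedron, and consider conforming, shape-regular and quasi-uniform triangulations with elements of diameter at most $h$. We assume no angle condition. The discrete fields $\vQ_h$ and $s_h$ are continuous and piecewise linear, with nodal values
\[
\vQ_h(x_i)=s_h(x_i)\big(\vn_i\otimes\vn_i-\tfrac13\vI\big)\in\cU.
\]
The discrete energy $E[\vQ_h;A]$ is the integral over $A$ of
\begin{equation}\label{eqn:discrete}
e(\vQ_h):=W(\vQ_h,\nabla\vQ_h)+\eps^{-2}\psi(s_h)+\varrho_h,\qquad 0\le\varrho_h\le C|\nabla s_h|^2.
\end{equation}
On each element, $\varrho_h$ is a constant that depends only on the nodal values there. We may take $\varrho_h=0$. In the discrete model we set $\cQ:=\cU$ and $\delta:=\max\{\eps,h\}$.

\begin{remark}[the method of \cite{BNW}]
Let $W=\frac12|\nabla\vQ|^2$ and let the mesh be weakly acute. By \cite[Lemma 1]{BNW}, the main part of the discrete energy of that paper equals
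\[
\frac12\int_\Om|\nabla\vQ_h|^2+\frac18\sum_{i,j}k_{ij}\big(s_h(x_i)-s_h(x_j)\big)^2\,|\vn_i\otimes\vn_i-\vn_j\otimes\vn_j|^2,
\]
where $0\le k_{ij}\lesssim h$ for $i\ne j$. Assigning each edge to an adjacent element puts the total energy in the form \eqref{eqn:discrete}.
\end{remark}

\noindent{\bf Retraction.}
Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the eigenvalues of $\vQ\in\Sz$, and let $\sigma$ be $-3\lambda_2$ truncated to $[-\frac12,1]$. We set $\cR\vQ:=\sigma(\vP-\frac13\vI)$, where $\vP$ is the spectral projection of $\lambda_1$ if $\sigma>0$ and of $\lambda_3$ if $\sigma<0$. In either case the spectral gap is at least $|\sigma|$. Therefore $\cR$ is a Lipschitz retraction onto $\cU$, similar to the one in \cite{BNW}. Since $s=-3\lambda_2$ on $\cU$, we have $|\nabla s_h|\lesssim|\nabla\vQ_h|$. Comparing with nodal values then gives the pointwise bounds
\begin{equation}\label{eqn:coercive}
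g(\vQ_h)+g(\cR\vQ_h)\lesssim e(\vQ_h),\qquad|\cR\vQ_h-\vQ_h|\lesssim h|\nabla\vQ_h|.
\end{equation}

\noindent{\bf Interpolation.}
Given a $\cU$-valued $H^1$ field $\vQ$, let $\mathbf{m}_i$ be its mean on $B_h(x_i)$. We define the discrete field $\cI\vQ$ by the nodal values $\mathbf{a}_i$, where $\mathbf{a}_i:=\cR\mathbf{m}_i$ if $h\le\eps$, and $\mathbf{a}_i$ is a point of $\cN$ nearest to $\mathbf{m}_i$ if $h>\eps$.

In the continuous models we let $\cI$ and $\cR$ be the identity and put $h=0$. This allows us to treat the three models at once. In all of them, a {\em local minimizer} is a field of finite energy whose energy cannot be lowered by an admissible change within a ball compactly contained in $\Om$. Global minimizers, under any boundary conditions, are local minimizers.

\begin{lemma}[interpolation]\label{lem:interp}
Let $A^+$ denote the closed $5h$-neighborhood of a set $A$.
\begin{enumerate}[(a)]
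\item $E[\cI\vQ;A]+\delta^{-2}\int_A|\cI\vQ-\vQ|^2\lesssim\cE[\vQ;A^+]$.
\item Fix $\vV\in H^1(D;\cN)$ and $D'\Subset D$. Let $\vQ$ be obtained from $\vV$ by a rotation, a translation and a dilation by $r$, and let $A$ be the image of $D'$. Then $E[\cI\vQ;A]=r\big(\int_{D'}W(\vV,\nabla\vV)+o(1)\big)$, uniformly as $\delta/r\to0$.
\item Let $\vQ$ be a local minimizer and let $B''\Subset B'\Subset B\Subset\Om$ be concentric balls, the first two possibly empty. If $\vQ'\in H^1(\Om;\cQ)$ equals $\cR\vQ$ outside $B$ and $h$ is small, then
\begin{equation}\label{eqn:compare}
E[\vQ;B]\le E[\cI\vQ';B']+C\,\cE[\vQ';B\setminus B'']+C\,E[\vQ;(\partial B)^+].
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Only the discrete model needs a proof. Let $T$ be an element and let $G$ be the mean of $g(\vQ)$ on its $h$-neighborhood. For vertices of $T$, Poincar\'e's inequality gives
\[
|\mathbf{m}_i-\mathbf{m}_j|^2+|\mathbf{a}_i-\mathbf{m}_i|^2\lesssim h^2G.
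\]
Here we have used that $\vQ$ takes values in $\cU$ if $h\le\eps$, and that $\delta=h$ otherwise. Moreover, $\eps^{-2}d(\mathbf{a}_i)^2\lesssim G$ in the first case, and $d(\mathbf{a}_i)=0$ in the second. This proves (a).

For (b), we rescale to $r=1$ and take any sequence of meshes with $\delta\to0$. At almost every $x$, the field $\vV$ is differentiable in the $L^2$ sense \cite[Section 6.1]{EG}, with derivative tangent to $\cN$. At the vertices of the element containing $x$, we thus have
\[
\mathbf{m}_i=\vV(x)+\nabla\vV(x)(x_i-x)+o(h),\qquad d(\mathbf{m}_i)=o(h).
\]
It follows that $\nabla\cI\vV\to\nabla\vV$, and that the last two terms of \eqref{eqn:discrete} tend to zero, almost everywhere. The densities are bounded by local means of $|\nabla\vV|^2$, so they are uniformly integrable and (b) follows.

For (c), we use the nodal values of $\cI\vQ'$ within distance $h$ of $B$, and those of $\vQ$ elsewhere. This competitor equals $\cI\vQ'$ on $B$. At a node $x_j$ where $\vQ$ is kept, the mean of $\vQ'=\cR\vQ$ on $B_h(x_j)$ differs from $\vQ(x_j)$ by at most $Ch\sup_{B_h(x_j)}|\nabla\vQ|$. The estimates of part (a), together with \eqref{eqn:coercive}, then bound the energy of the competitor on the modified elements outside $B'$ by the last two terms of \eqref{eqn:compare}.
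\end{proof}

\section{$\Gamma$-convergence of the energies}\label{sec:gamma}

\subsection{Lim-sup property: Construction of optimal lines}

We first show how to join two line fields that have the same double cover. The argument is the projection method of \cite{HKL}, with a perturbation chosen to be odd.

\begin{lemma}[gluing]\label{lem:glue}
On a double cover of an open set in $\R^2$ or $\R^3$, let $\zeta$ be an odd, locally Lipschitz map into the unit circle of $\mathbb{C}$, and let $\vn_0,\vn_1$ be odd $H^1_{\rm loc}$ maps into $\Sp^2$. Let $\chi$ be a Lipschitz function from the base to $[0,1]$, and let $\varphi$ be a bounded weight. There is an odd $H^1_{\rm loc}$ map $\vn$ into $\Sp^2$ that equals $\vn_j$ on $\{\chi=j\}$ and satisfies
\[
\int_{\{0<\chi<1\}}\varphi^2|\nabla\vn|^2\lesssim\int_{\{0<\chi<1\}}\varphi^2\big(|\nabla\vn_0|^2+|\nabla\vn_1|^2+|\nabla\zeta|^2+|\vn_0-\vn_1|^2|\nabla\chi|^2\big).
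\]
\end{lemma}
\begin{proof}
Let $\vv:=(1-\chi)\vn_0+\chi\vn_1$. Fix a Lipschitz function $\beta$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ near $1$. For $\mathbf{a}\in\mathbb{C}^3$ with $|\mathbf{a}|\le\frac14$, the field $\vv_{\mathbf a}:=\vv+\beta(|\vv|)\operatorname{Re}(\mathbf{a}\zeta)$ is odd, and
\[
|\nabla\vv_{\mathbf a}|\lesssim|\nabla\vn_0|+|\nabla\vn_1|+|\nabla\zeta|+|\vn_0-\vn_1||\nabla\chi|.
\]
Let $\mathbf a$ be uniformly distributed. Where $|\vv|\ge\frac12$ we have $|\vv_{\mathbf a}|\ge\frac14$. Elsewhere $\vv_{\mathbf a}$ has a bounded density in $\R^3$. The mean of $|\vv_{\mathbf a}|^{-2}$ is therefore uniformly bounded. By Fubini's theorem, $\vn:=\vv_{\mathbf a}/|\vv_{\mathbf a}|$ has the stated properties for some $\mathbf a$.
\end{proof}

When the cover is trivial, we take $\zeta=\pm1$ on the two sheets.

\begin{lemma}[optimal cell]\label{lem:block}
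Given $\eta>0$, there are $R$, $H$ and a field $\vV\in H^1(K(R,H);\cN)$ that equals the wedge near $\partial K(R,H)$ and satisfies
\[
\int_{K(R,H)}W(\vV,\nabla\vV)\le(\tau+\eta)H\log R.
\]
\end{lemma}
\begin{proof}
Let $R$ and $H$ be large. By \eqref{eqn:tau}, there is a non-orientable field $\vV_0$ with energy at most $\tau H\log(2R)+1$. Its double cover is that of $\zeta=e^{i\theta/2}$.

Let $J:=\lfloor\sqrt{\log R}\rfloor$. Among the $J$ dyadic shells that follow the innermost one, some shell carries energy $O(HJ)$. We choose such a shell, and a similar one near $|x'|=R$. Likewise, at distance between $1$ and $\sqrt H+1$ from each end of the cell, we choose a slab of unit height with energy $O(\sqrt H\log R)$.

Take a product cutoff $\chi$ that varies only in these two shells and two slabs. Lemma \ref{lem:glue} joins $\vV_0$ to the wedge across them. The transition layers, and the wedge in the region outside them, have total energy at most $CHJ+C(R)\sqrt H$. We conclude by choosing first $R$ and then $H$.
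\end{proof}

\noindent{\bf Reference field.}
Let $S$ be a polygon without boundary in $\R^3$, given by at most $N$ sides. Every vertex has even degree, so we may orient $S$ as a closed current. Its Biot-Savart field $\int_S|x-y|^{-3}\,dy\times(x-y)$ is curl free off $S$, and its circulation on a loop is $4\pi$ times the linking number. If $\omega$ is the multivalued potential of this field, then $\zeta_S:=e^{i\omega/4}$ is defined up to sign. It changes sign exactly along the loops that link $S$ an odd number of times. Each side contributes at most twice the inverse of the distance to it, whence $|\nabla\zeta_S|\le N/\dist(x,S)$.

We identify $\zeta_S$ with the director $(\operatorname{Re}\zeta_S,\operatorname{Im}\zeta_S,0)$, and set
\[
\varphi_S(x):=\min\{1,\delta^{-1}\dist(x,S)\}.
\]
The field $\varphi_S\vQ_*(\zeta_S)$ takes values in $\cU$. Its energy density is at most $C_N\max\{\delta,\dist(x,S)\}^{-2}$. We shall use that, for any segment $\sigma$ and any bounded set $D$,
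\begin{equation}\label{eqn:segment}
\int_D\max\{\delta,\dist(x,\sigma)\}^{-2}dx\le C|\sigma|L+O(1).
\end{equation}

\begin{lemma}[recovery fields]\label{lem:recovery}
Let $S_\delta$ be polygons without boundary and with at most $N$ sides, and let $D\Subset D_1$ be bounded open sets. Let $Z_j\subset D_1$ be finitely many disjoint closed cylinders of heights $h_j$, such that $S_\delta\cap Z_j$ is the axis of $Z_j$. Assume that the total length of the sides of $S_\delta$ in $D_1\setminus\bigcup Z_j$ is at most $\eta$. Then there are fields $\vQ=\varphi_{S_\delta}\vQ_*(\vn)$, with $\vn=\zeta_{S_\delta}$ outside the cylinders, such that $\cE[\vQ;D]\lesssim L$ and
\[
\limsup_{\delta\to0}L^{-1}E[\cI\vQ;D]\le(\tau+\eta)\sum_jh_j+C_N\eta,\qquad\Ar_D(\Gamma(\vQ)+S_\delta)\to0.
\]
\end{lemma}
\begin{proof}
We proceed in three steps.

\step{Step 1: Passage to the wedge.}
By \eqref{eqn:segment}, the reference field has energy at most $C_N\eta L+O(1)$ outside the cylinders. In $Z_j$ it has the same double cover as the wedge around the axis. Let $Z_j'\Subset Z_j$ be a coaxial cylinder, with $\sum_j(h_j-h_j')\le\eta$. We apply Lemma \ref{lem:glue} with a fixed cutoff and the weight $\varphi_{S_\delta}$ to obtain a director that equals the wedge near $Z_j'$. By \eqref{eqn:segment}, the cost is again at most $C_N\eta L+O(1)$.

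\step{Step 2: Insertion of cells.}
Take $R$, $H$ and $\vV$ from Lemma \ref{lem:block}, and let $\rho$ be the radius of $Z_j'$. For each scale $r=\rho R^{-i}\ge\delta L$ with $i\ge1$, we stack as many copies of the cell as fit in $Z_j'\cap\{r<|x'|<Rr\}$. In each of them we replace the wedge by the corresponding copy of $\vV$. The result is in $H^1$, because the wedge is invariant under dilations and axial translations.

There are at most $L/\log R$ scales. By Lemma \ref{lem:interp}(b), each contributes at most $(\tau+\eta+o(1))h_j\log R$ to $E[\cI\vQ;D]$. The unused ends of the stacks have energy $O(1)$ in total. The region around the axis below the last scale has energy $O(\log L)$. Applying Lemma \ref{lem:interp}(a) outside the cells gives the energy bound.

\step{Step 3: Defect polygon.}
Let $\Sigma$ be a cone over $S_\delta$, which we may assume to be in general position with respect to the lattice. Off $\Sigma$ the director $\vn$ has a single-valued branch, which changes sign across $\Sigma$. On a good cube at distance at least $10\delta$ from $S_\delta$, the vectors $\pm\vn_v$ are close to the mean of a local lifting of $\vQ$. We choose the sign of $\vn_v$ according to the branch at $v$. An edge of such a cube is then flipped if and only if it crosses $\Sigma$ an odd number of times.

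The remaining cubes are $O(L/\delta)$ in number. Hence, up to the boundary of a surface of area $O(\delta L)$, the polygon $\Gamma(\vQ)$ consists of the dual edges of the faces that $S_\delta$ pierces an odd number of times. Coning in each lattice cube shows that this polygon and $S_\delta$ bound a surface of area $O(\delta)$ in $D$.
\end{proof}

\subsection{Equicoercivity and compactness}

Lemma \ref{lem:polygon} only bounds the length of the defect polygon by $O(L)$. To improve this we use a rough form of the planar lower bound of Jerrard \cite{Jer} and Sandier \cite{San}; see \cite{Can} for the sharp one-constant form.

\begin{lemma}[planar lower bound]\label{lem:planar}
Let $\sigma$ be a square of side $t$, with $t/\delta$ large. Let $\vu\in H^1(\sigma;\Sz)$ have an $H^1$ trace that takes values in $\{d\le d_0/2\}$ and is odd. Then
\[
\int_\sigma g(\vu)+t\int_{\partial\sigma}g(\vu)\ge c\log(t/\delta),
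\]
where $g$ involves only tangential derivatives.
\end{lemma}
\begin{proof}
We may assume that the left hand side is at most $\lambda:=\log(t/\delta)$. We extend $\vu$ constantly along rays to the concentric square of side $3t$, and mollify at scale $\delta$. The Dirichlet energy of the result is bounded by a multiple of the left hand side.

The trace has small oscillation at scale $\delta$, so the mollified field stays in $\{d\le d_0\}$ outside the $\delta$-neighborhood of $\sigma$. Any point where it leaves this set is the center of a disc of radius $\delta$ with energy at least $c$. Such points can thus be covered by discs of total radius $O(\lambda\delta)$.

As in \cite{Jer,San}, we dilate the discs at a common rate, merging those that touch, until their total radius is $t/4$. At every stage some disc has an odd boundary loop. If its radius is $r$, this loop has Dirichlet energy at least $c/r$. Integration gives the lower bound $c\log(t/(C\lambda\delta))\ge c\lambda/2$.
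\end{proof}

\begin{lemma}[coarse-graining]\label{lem:coarse}
Let $\int_\Om g(\vQ)\lesssim L$, $U\Subset\Om$ and $0<a<1$. For small $\delta$ there is a polygonal cycle $P$ in $U$ with
\[
|P|(U)\le C_a,\qquad\Ar_U(P+\Gamma(\vQ))\le\delta^a.
\]
\end{lemma}
\begin{proof}
Let $j:=\lceil\delta^{-(1-a)/2}\rceil$ and $t:=j\delta$. Consider the $j^3$ coarse lattices $t\mathbb{Z}^3+y$ with $y\in\delta\mathbb{Z}^3$, and let $G_1$, $G_2$ be their skeleta in a neighborhood of $\overline U$. By averaging and \eqref{eqn:poincare}, we can choose $y$ so that
\[
t\int_{G_2}g(\widetilde\vQ)+t^2\int_{G_1}g(\widetilde\vQ)\lesssim L,
\]
and so that $O(L/t)$ bad cubes touch $G_2$ and $O(L/(tj))$ bad cubes touch $G_1$.

Let $P$ consist of the dual edges of the coarse faces that $\Gamma(\vQ)$ pierces an odd number of times. It is a cycle. If no bad cube touches the boundary of such a face, Lemmas \ref{lem:polygon}(b) and \ref{lem:planar} apply to it. The number of edges of $P$ is therefore $O(L/(t\log j))+O(L/(tj))$, and $|P|(U)\le C_a$.

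We now join each point of $\Gamma(\vQ)\cap G_2$ to the center of its coarse face. In each coarse cube, these segments together with $\Gamma(\vQ)$ and $P$ form a closed polygon, which we cone from the center of the cube. The added segments cancel between neighboring cubes. The total area of the cones is $O(tL)$, which is less than $\delta^a$ for small $\delta$.
\end{proof}

\subsection{Lim-inf property: Packing of cells}

The next lemma turns information on the defect polygon into energy. It allows us to remove a set of small volume, which will prevent us from counting any energy twice.

\begin{lemma}[energy of a cell]\label{lem:cell}
Given $R$, $H$, $B$ and $\eta>0$, there is $\theta>0$ with the following property. Let $K$ be a copy of $K(R,H)$ at scale $r\ge\delta/\theta$ whose convex hull lies in $U\Subset\Om$, and let $\int_Kg(\vQ)\le Br$. Parametrize the coaxial circles in $K$ by their radius and height. Assume that, for at least a quarter of the parameters, $\Gamma(\vQ)$ crosses the disc spanned by the circle an odd number of times. Then
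\[
\int_{K\setminus A}W(\vQ,\nabla\vQ)\ge(m(R,H)-\eta)\,r\qquad\text{whenever }|A|\le\theta r^3.
\]
\end{lemma}
\begin{proof}
Suppose that this fails along a sequence $\theta\to0$, and normalize $K=K(R,H)$. A subsequence of the fields converges weakly in $H^1(K)$ and strongly in $L^2(K)$ to some $\vV\in H^1(K;\cN)$. The coefficients of the quadratic forms $\chi_{K\setminus A}W(\vQ,\cdot)$ are bounded and converge in measure to those of $W(\vV,\cdot)$. Hence $\int_KW(\vV,\nabla\vV)\le m(R,H)-\eta$, and $\vV$ must be orientable. In particular, it is even on almost every circle.

We now work in a compact subset of $K$ that contains most of the circles. There, $\widetilde\vQ$ is bounded in $H^1$ and converges to $\vV$ in $L^2$, by \eqref{eqn:poincare}. On each circle we have $\|\vu\|_{L^\infty}^2\lesssim\|\vu\|_{L^2}\|\vu\|_{H^1}$. Thus $\widetilde\vQ$ is uniformly close to $\vV$, and hence even, on all circles except for a set of parameters of measure $o(1)$. Moreover, there are $O(1/\delta)$ bad cubes, and they meet a set of circles of measure $O(\delta)$. By Lemma \ref{lem:polygon}(b), this contradicts the assumption on $\Gamma(\vQ)$.
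\end{proof}

We next show that a cycle which cannot be shortened much by small modifications is mostly straight and isolated.

\begin{lemma}[straight cylinders]\label{lem:straight}
Let $U'\Subset U$, $\Lambda>0$, $H\ge1$ and $0<\kappa<\frac18$. There are $\omega>0$ and $C_1>0$ such that the following holds for all small $w$. Let $P$ be a polygonal cycle in $U$ with $|P|(U)\le\Lambda$, and assume that
\begin{equation}\label{eqn:almost-min}
|P'|(U)\ge|P|(U)-\omega\qquad\text{for every polygonal cycle $P'$ in $U$ with }\Ar_U(P+P')\le C_1w.
\end{equation}
Then there are disjoint cylinders $Z_j\subset U$, given in their own coordinates by $|x'|<\kappa w/50$, $0<z<h_j$, with $w/4\le h_j\le2w$, such that:
\begin{enumerate}[(a)]
\item $\sum_jh_j\ge|P|(U')-4\kappa\Lambda$;
\item there are functions $p_j:(0,h_j)\to\R^2$, with $(p_j(z),z)\in P$ and $|p_j|\le\kappa w/100$, whose total variation is at most $\kappa w/(100H)$;
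\item if $N_j(z)\ge1$ is the number of points of $P\cap Z_j$ at height $z$, then $\sum_j\int_0^{h_j}(N_j-1)\,dz\le4\kappa\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\vartheta:=(\kappa/(400H))^2$ and $\omega:=\kappa\vartheta\Lambda/8$. Each modification of $P$ below bounds a surface of area $O(\Lambda w)$, which determines $C_1$.

\step{Step 1: Straight arcs.}
We decompose $P$ into edge-disjoint paths that are either closed or have both ends outside $U$. We cut the paths of length at least $w$ into arcs of length between $w$ and $2w$. Let $\mathcal{A}$ be the family of those arcs, and of those shorter paths, that come within distance $5w$ of $U'$. The short paths in $\mathcal{A}$ are closed.

Let $\overline P$ be obtained from $P$ by deleting these short paths and replacing each arc $\gamma\in\mathcal{A}$ by its chord, of length $c_\gamma$. By \eqref{eqn:almost-min}, the short paths have total length at most $\omega$, and $\sum(|\gamma|-c_\gamma)\le\omega$. We call $\gamma$ {\em straight} if $|\gamma|\le(1+\vartheta)c_\gamma$. The other arcs have total length at most $2\omega/\vartheta$.

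\step{Step 2: Isolation.}
The {\em middle} of a straight arc is its chord with a length $\kappa w$ removed at each end. Two straight arcs {\em collide} if their middles are at distance at most $\kappa w/20$. Choose a maximal family of colliding pairs in which no arc appears twice. Applying \eqref{eqn:reconnect} to each pair shortens $\overline P$ by $\kappa w$ per pair. By \eqref{eqn:almost-min}, the arcs in these pairs have total length at most $4\omega/\kappa$.

The remaining straight arcs $\gamma_j$ do not collide. Hence the cylinders $Z_j$ of radius $\kappa w/50$ around their middles are disjoint. Their heights satisfy $h_j\ge w/4$ and $|\gamma_j|-h_j\le3\kappa|\gamma_j|$. Adding up the losses, we find
\begin{equation}\label{eqn:losses}
\text{length of }\mathcal{A}-\sum_jh_j\le\omega+\frac{2\omega}\vartheta+\frac{4\omega}\kappa+3\kappa\Lambda\le4\kappa\Lambda.
\end{equation}
We keep only the cylinders whose arcs meet $U'$. Then (a) follows from \eqref{eqn:losses}.

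\step{Step 3: Transverse variation.}
Parametrize $\gamma_j$ by arc length. The horizontal and vertical components of its velocity satisfy $|\dot\gamma_\perp|^2\le2(1-\dot\gamma_z)$. By Cauchy-Schwarz,
\[
\int|\dot\gamma_\perp|\le\big(2\vartheta c_{\gamma_j}|\gamma_j|\big)^{1/2}\le3\sqrt\vartheta\,w\le\frac{\kappa w}{100H}.
\]
Let $p_j(z)$ be the horizontal position of the first point of $\gamma_j$ at height $z$. These points are visited in increasing order of $z$, so (b) holds.

Finally, $\int N_j\,dz\le|P|(Z_j)$, and the cylinders that we kept meet only members of $\mathcal{A}$. Every discarded cylinder contains a length at least $h_j$ of its own arc. Therefore \eqref{eqn:losses} also gives (c).
\end{proof}

\begin{prop}[lim-inf inequality]\label{prop:liminf}
Let $\vQ\in H^1(\Om;\Sz)$ satisfy $\int_\Om g(\vQ)\lesssim L$ and $\Gamma(\vQ)\to S$. Then, for every open set $U\subset\Om$,
\[
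\liminf_{\delta\to0}\frac1L\int_UW(\vQ,\nabla\vQ)\,dx\ge\tau\,|S|(U).
\]
\end{prop}
\begin{proof}
We may assume that $U\Subset\Om$. We fix $U'\Subset U$, the numbers $R$ and $H$, and $\eta\in(0,\frac14)$. We write $\Gamma:=\Gamma(\vQ)$ and $m:=m(R,H)$, and split the proof into five steps.

\step{Step 1: Selection of scales.}
Define
\[
\Phi(a):=\inf\big\{|P|(U):\ P\text{ is a polygonal cycle in }U,\ \Ar_U(P+\Gamma)\le\delta^a\big\}.
\]
This function is nondecreasing in $a$. By Lemma \ref{lem:coarse}, $\Phi(1-\eta)\le\Lambda-1$ for some $\Lambda$ independent of $\delta$. Fix $\kappa\in(0,\frac18)$ and take $\omega$ from Lemma \ref{lem:straight}; decreasing $\omega$ if necessary, we may assume $\omega\le1$.

Divide $[\eta,1-\eta]$ into $M\ge2\Lambda/(\omega\eta)$ equal intervals $[a_{i-1},a_i]$. At least $(1-\eta)M$ indices satisfy $\Phi(a_i)-\Phi(a_{i-1})\le\omega/2$, and we retain only these. For each of them we choose $P_i$ with
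\[
\Ar_U(P_i+\Gamma)\le\delta^{a_i},\qquad|P_i|(U)\le\Phi(a_i)+\omega/2.
\]
Since $P_i\to S$ in $U$, (F1) gives $|P_i|(U')\ge|S|(U')-o(1)$.

Put $w_i:=\delta^{a_{i-1}}/L$. If $\Ar_U(P_i+P')\le C_1w_i$ and $\delta$ is small, then $\Ar_U(P'+\Gamma)\le\delta^{a_{i-1}}$. Consequently $|P'|(U)\ge\Phi(a_{i-1})\ge|P_i|(U)-\omega$. Lemma \ref{lem:straight} thus applies to $P_i$ with $w=w_i$, and provides cylinders $Z_j$.

\step{Step 2: Disjoint cells.}
Fix $i$, and consider the scales
\[
r=(2R)^{-\nu},\quad\nu\in\mathbb{N},\qquad\delta^{a_i}L\le r\le w_i/L.
\]
Their number is $(a_i-a_{i-1}+o(1))L/\log(2R)$. For each such $r$ we divide $(0,h_j)$ into intervals $I$ of length $Hr$, leaving a remainder of relative size $o(1)$. To $I$ we associate the cell
\[
K_I:=\{r<|x'-p_j(z_I)|<Rr\}\times I\subset Z_j,
\]
where $z_I$ is the midpoint of $I$. We call $K_I$ {\em regular} if the oscillation of $p_j$ on $I$ is at most $r/4$, and $N_j(z)=1$ for at least half of the $z\in I$.

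By Lemma \ref{lem:straight}(b), the intervals in $(0,h_j)$ that violate the first condition have total length at most $4H\cdot\kappa w_i/(100H)\le\kappa h_j$. By (c), those that violate the second have total length at most $8\kappa\Lambda$, summed over $j$. At each scale, the regular cells therefore have total height at least
\begin{equation}\label{eqn:height}
|S|(U')-13\kappa\Lambda-o(1).
\end{equation}
A point $(x',z)$ of a regular cell satisfies $\frac34r<|x'-p_j(z)|<(R+\frac14)r$. Since $R+\frac14<\frac34\cdot2R$, the regular cells of all scales are pairwise disjoint.

\step{Step 3: Discarding cells.}
Let $\Sigma_i$ be a surface of area at most $2\delta^{a_i}$ with $\partial\Sigma_i=P_i+\Gamma$ in $U$. Let $A_i$ be the union of all cylinders that belong to indices greater than $i$. Their radii are at most $\delta^{a_i}/L$, whence $|A_i|\lesssim\delta^{2a_i}$.

We discard a regular cell $K$ of scale $r$ if one of the following holds:
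\[
\cH^2(\Sigma_i\cap K)>L^{-1/2}r^2,\qquad|A_i\cap K|>L^{-1/2}r^3,\qquad\int_Kg(\vQ)>Br.
\]
Recall that the cells are disjoint and that $r\ge\delta^{a_i}L$. At each scale, the first two conditions thus remove a total height $O(L^{-1/2})$. The third removes a total height $O(HL/B)$ from all scales together. We fix $B$ so large that this is at most $\eta L/M$.

\step{Step 4: Energy of the remaining cells.}
In a regular cell, at least half of the circles lie at a height where $N_j=1$. Their discs are crossed by $P_i$ exactly once, because $|p_j(z)-p_j(z_I)|<r$. If such a circle avoids $\Sigma_i$, then $\Gamma$ crosses its disc an odd number of times. The circles that meet $\Sigma_i$ form a set of parameters of measure at most $\cH^2(\Sigma_i\cap K)=o(r^2)$. Since $\delta/r\to0$, Lemma \ref{lem:cell} gives
\[
\int_{K\setminus A_i}W(\vQ,\nabla\vQ)\ge(m-o(1))\,r=\frac{m-o(1)}H\times(\text{height of }K),
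\]
uniformly over the remaining cells.

\step{Step 5: Summation.}
The sets $K\setminus A_i$ are pairwise disjoint, also for different indices $i$, by the definition of $A_i$. Since $W\ge0$, we may add their energies. Using \eqref{eqn:height}, we obtain
\[
\liminf_{\delta\to0}\frac1L\int_UW(\vQ,\nabla\vQ)\ge\frac mH\left(\frac{(1-\eta)(1-2\eta)}{\log(2R)}\big(|S|(U')-13\kappa\Lambda\big)-\eta\right).
\]
We let $\kappa\to0$, then $\eta\to0$, and then $U'\uparrow U$. Taking the supremum over $R$ and $H$ completes the proof.
\end{proof}

\subsection{$\Gamma$-convergence}

We can now prove the first main result.

\begin{theorem}[line tension limit]\label{thm:gamma}
Assume (W) and (f), and let $\delta\to0$. The following holds for the Landau - de Gennes model, the uniaxially constrained model and its discretization, with the same constant $\tau$ given by \eqref{eqn:tau}.
\begin{enumerate}[(a)]
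\item If $E[\vQ;\Om]\lesssim L$, then a subsequence of $\Gamma(\vQ)$ converges to a cycle $S$ in $\Om$ of finite length.
\item If $E[\vQ;\Om]\lesssim L$ and $\Gamma(\vQ)\to S$, then $\liminf L^{-1}E[\vQ;U]\ge\tau|S|(U)$ for every open set $U\subset\Om$.
\item If $\Om$ is convex and $S$ is a cycle in $\Om$ of finite length, there are admissible fields with $\Gamma(\vQ)\to S$ and $L^{-1}E[\vQ;\Om]\to\tau|S|(\Om)$.
\end{enumerate}
\end{theorem}
\begin{proof}
In all three models $g(\vQ)\lesssim e(\vQ)$, by (W), (f) and \eqref{eqn:coercive}. Proposition \ref{prop:liminf} thus gives (b). Lemma \ref{lem:coarse}, (F1) and a diagonal argument give a limit $S$ as in (a), and its length is finite by (b).

To prove (c), we assume $0\in\Om$ and restrict $S$ to $s\Om$, with $s$ as in (F3). By (F2), we can approximate the restriction by inscribed polygons, without changing the boundary or increasing the length. We attach radial half-lines at the boundary points and dilate by $1/s$. Letting $s\to1$, we obtain polygons without boundary that converge to $S$ in $\Om$. Their lengths in $\overline\Om$ have upper limit at most $|S|(\Om)$.

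For each such polygon we apply Lemma \ref{lem:recovery}, in a small neighborhood of $\overline\Om$, with cylinders that cover all but $\eta$ of its length. By Lemmas \ref{lem:interp}(a) and \ref{lem:polygon}(c), $\Gamma(\cI\vQ)$ has the same limit as $\Gamma(\vQ)$. A diagonal argument and part (b) finish the proof.
\end{proof}

\section{Convergence of minimizers}\label{sec:min}

To compare a local minimizer with a recovery field, we must match boundary data about which we only know an energy bound. In this section $D\ni0$ is a bounded convex open set, and $t:=\delta^{1/2}$. For $\vu\in H^1(\partial D;\cQ)$ we set
\[
\Theta(\vu):=\int_{\partial D}|\nabla\vu|^2+\delta^{-2}f(\vu).
\]
If $X\subset\partial D$ is finite, we write $\varphi_X:=\min\{1,\delta^{-1}\dist(\cdot,\R_+X)\}$, with $\varphi_\emptyset:=1$.

\subsection{Extension of boundary data}
The first lemma adapts the grid construction of \cite{Luc,Can}.

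\begin{lemma}[boundary layer]\label{lem:layer}
Let $\Theta:=\Theta(\vu)\le L^2$ and let $\delta$ be small. There are a set $X_\delta\subset\partial D$, with an even number $\#X_\delta\le C\Theta/L$ of points, and a field $\vV\in H^1_{\rm loc}(\partial D\setminus X_\delta;\cN)$, odd around each of these points, such that:
\begin{enumerate}[(a)]
\item $\int_{\partial D}\varphi_{X_\delta}^2|\nabla\vV|^2\lesssim\Theta$, and $\int_{\partial D}|\vV-\vu|^2\lesssim t^2\Theta$ if $X_\delta=\emptyset$;
\item there is a $\cQ$-valued field on $D\setminus(1-t)D$, with traces $\vu$ and $\varphi_{X_\delta}(x)\vV(x/(1-t))$, whose energy $\cE$ is $O(t\Theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We proceed in three steps.

\step{Step 1: Grid.}
We identify $\partial D$ with the unit sphere by radial projection, and divide it into faces that are uniformly bi-Lipschitz to squares of side $t$. After averaging over rotations, we may assume that $\vu$ is in $H^1$ on the one-skeleton $G$ of this grid, and that $t\int_G(|\nabla\vu|^2+\delta^{-2}f(\vu))\lesssim\Theta$. On each edge,
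\[
\sup d(\vu)^2\lesssim\frac1t\int d(\vu)^2+\int d(\vu)|\nabla\vu|\lesssim\frac{\delta\,\Theta}t\to0.
\]
Let $X_\delta$ consist of the centers of the faces whose boundary loop is odd. Their number is even, since each edge belongs to two faces. It is $O(\Theta/L)$ by Lemma \ref{lem:planar}.

\step{Step 2: The field $\vV$.}
We put $\vV:=\pi(\vu)$ on $G$. For a face $\sigma$, let $\theta_\sigma:=t\int_{\partial\sigma}|\nabla\vu|^2$. If $\theta_\sigma$ is below a small constant, the loop has small oscillation. We then let $\vV$ be the projection onto $\cN$ of its harmonic extension, which has energy $O(\theta_\sigma)$.

Otherwise, we extend the loop constantly along rays to the outer half of $\sigma$. There we use Lemma \ref{lem:glue} to join it to a constant if it is even, and to the wedge around the center if it is odd. The cost is $O(\theta_\sigma+1)=O(\theta_\sigma)$. The wedge adds $O(L)$ to the weighted energy in each odd face. Summing over the faces, and using Poincar\'e's inequality in each of them, we obtain (a).

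\step{Step 3: The layer.}
Over each face, the layer is a prism of size $t$. We prescribe the two traces on its top and bottom. On its sides we interpolate linearly between $\vu$ and $\pi(\vu)$. These values lie in $\cQ$, and their potential is bounded by $Cf(\vu)$. We extend to the prism constantly along rays from its center. The energy in the prism is then at most $Ct$ times the energy on its boundary, and (b) follows.
\end{proof}

Suppose now that $\Theta(\vu)\lesssim L$. Then $\#X_\delta$ is bounded, and along a subsequence each point $x\in X_\delta$ converges to some $x^\infty\in\partial D$. We denote by $X$ the sum modulo two of these limits.

\begin{prop}[sharp extension]\label{prop:extension}
Along this subsequence, and for every $\eta>0$, there are fields $\vQ'\in H^1(D;\cQ)$ with trace $\vu$, and a polygon $T$ with $\partial T=X$, such that $\cE[\vQ';D]\lesssim L$, $\Gamma(\vQ')\to T$ in $D$, and, for all small $s>0$,
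\[
\limsup_{\delta\to0}\frac{E[\cI\vQ';(1-s)D]}L\le\tau\,\ell(X)+C\eta,\qquad
\limsup_{\delta\to0}\frac{\cE[\vQ';D\setminus(1-s)D]}L\le Cs.
\]
The polygon $T$ meets $\partial D$ only at $X$.
\end{prop}
\begin{proof}
Let $T_0$ be a shortest pairing of $X$ by segments. Let $S_\delta$ consist of $(1-\eta)T_0$ and, for each $x\in X_\delta$, of the segment $[(1-\eta)x^\infty,(1-\eta)x]$ and the outward radial half-line from $(1-\eta)x$. This polygon has no boundary and a bounded number of sides. In $D$ it converges to the polygon $T$ made of $(1-\eta)T_0$ and the segments $[(1-\eta)x,x]$, $x\in X$.

We choose thin disjoint cylinders, compactly contained in $D$, that cover all but $\eta$ of the length of $(1-\eta)T_0$ and stay away from the other sides. Lemma \ref{lem:recovery}, with $D_1=(1+\eta)D$ and $C\eta$ in place of $\eta$, gives fields $\varphi_{S_\delta}\vQ_*(\vn_1)$ with the required energy and limit. Near $\partial D$ we have $\vn_1=\zeta_{S_\delta}$ and $\varphi_{S_\delta}=\varphi_{X_\delta}$.

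It remains to correct the trace. Let $\lambda:=L^{-1/2}$. In $D\setminus(1-t)D$ we use the field of Lemma \ref{lem:layer}(b). In the layer $(1-t)D\setminus(1-\lambda)D$, let $\vn_0$ be the director of $\vV$, extended constantly along rays. It has the same double cover as $\zeta_{S_\delta}$, because both are odd around each of the radial half-lines. We join $\vn_0$ to $\vn_1$ across this layer by Lemma \ref{lem:glue}, with the weight $\varphi_{X_\delta}$. The energy in the two layers is
\[
O(tL+\lambda L+\lambda^{-1})=O(\sqrt L).
\]
The last assertion on the energy now follows from \eqref{eqn:segment}.
\end{proof}

\subsection{Local minimizers}

We are ready to prove the second main result.

\begin{theorem}[convergence of local minimizers]\label{thm:min}
Assume (W) and (f), and let $\delta\to0$. In any of the three models, let $\vQ$ be local minimizers with $E[\vQ;\Om]\lesssim L$. Along a subsequence, the following holds.
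\begin{enumerate}[(a)]
\item $\Gamma(\vQ)\to S$, where $S$ is a locally finite union of pairwise disjoint straight segments with no endpoints in $\Om$. In every ball $B\Subset\Om$, $S$ has least length among the chains modulo two with the same boundary.
\item $L^{-1}e(\vQ)\,dx$ converges weakly, as measures in $\Om$, to $\tau$ times the length measure on $S$.
\item $\vQ\to\vV$ strongly in $H^1_{\rm loc}(\Om\setminus S)$. The field $\vV$ takes values in $\cN$, and it minimizes the Oseen-Frank energy with respect to changes compactly supported in any ball $B\Subset\Om\setminus S$.
\end{enumerate}
\end{theorem}
\begin{proof}
We pass to a subsequence such that $\Gamma(\vQ)\to S$ and $L^{-1}e(\vQ)\,dx\rightharpoonup\mu$. Theorem \ref{thm:gamma}(b) gives $\mu\ge\tau|S|$ as measures. By \eqref{eqn:coercive} and Lemma \ref{lem:polygon}(c), we also have $\Gamma(\cR\vQ)\to S$.

\step{Step 1: Comparison in a ball.}
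Fix a center in $\Om$. For almost every admissible radius, the ball $B$ satisfies $\mu(\partial B)=0$. By Fatou's lemma, we may also assume that the trace $\vu$ of $\cR\vQ$ on $\partial B$ satisfies $\Theta(\vu)\lesssim L$ along a further subsequence. Let $\vQ'$ be the field of Proposition \ref{prop:extension} in $B$, and $\cR\vQ$ outside $B$. We apply \eqref{eqn:compare}, divide by $L$, and let $\delta\to0$. Letting $B''\uparrow B$ and then $\eta\to0$, we obtain
\[
\mu(B)\le\tau\,\ell(X).
\]

\step{Step 2: Identification of the boundary.}
For fixed $\eta$, a subsequence of $\Gamma(\vQ')$ converges to a cycle $S'$, by Lemma \ref{lem:coarse} and (F1). It equals $T$ in $B$ and $S$ outside $\overline B$. The energy of $\vQ'$ does not concentrate on $\partial B$, so Proposition \ref{prop:liminf} shows that $S'$ has no length there. Neither does $S$. Since both $S$ and $S'$ are cycles, the restriction of $S$ to $B$ has boundary $\partial T=X$. Therefore
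\[
\tau\,\ell(X)\le\tau|S|(B)\le\mu(B)\le\tau\,\ell(X).
\]
It follows that $\mu=\tau|S|$ in $B$, and that $S$ has least length in $B$. By (F2), it consists there of finitely many chords. Two of them cannot meet in $B$, by \eqref{eqn:reconnect}. This proves (a) and (b).

\step{Step 3: Bounded energy away from $S$.}
Let $B_{3r}\Subset\Om\setminus S$, and set $F(s):=E[\vQ;B_s]$. By (b), $F(2r)=o(L)$. Moreover, $\int_r^{2r}E[\vQ;(\partial B_s)^+]\,ds\lesssim hL\to0$. Given a small $c>0$, the radii $s\in(r,2r)$ with
\[
F'(s)\le cL,\qquad E[\vQ;(\partial B_s)^+]\le1
\]
thus form a set of measure at least $r/2$.

For such a radius, the trace of $\cR\vQ$ satisfies $\Theta\lesssim F'(s)$, and Lemma \ref{lem:layer} gives $X_\delta=\emptyset$. The field it provides is then orientable. We extend its director along rays, and join it to a constant across a layer of relative thickness $\lambda:=(4+\Theta)^{-1/2}$ by Lemma \ref{lem:glue}. The resulting competitor has energy $O(t\Theta+\lambda\Theta+\lambda^{-1})$. Using \eqref{eqn:compare} with $B'=\emptyset$, we deduce
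\[
F(s)\le C_2\big(F'(s)^{1/2}+1\big),
\]
where $C_2$ may depend on $r$. If $F(r)\ge2C_2$, then $(-1/F)'\ge(2C_2)^{-2}$ on a set of measure $r/2$, whence $F(r)\le8C_2^2/r$. In either case $F(r)$ is bounded. A subsequence of $\vQ$ therefore converges weakly in $H^1_{\rm loc}(\Om\setminus S)$ to an $\cN$-valued field $\vV$, and so does $\cR\vQ$.

\step{Step 4: Minimality and strong convergence.}
Let $B\Subset\Om\setminus S$ be a ball, and let $\vV'\in H^1(B;\cN)$ equal $\vV$ near $\partial B$. We perturb the radius and pass to a subsequence. We may then assume that $\Theta(\cR\vQ)$ is bounded on $\partial B$, that $\cR\vQ\to\vV$ in $L^2(\partial B)$, and that the weak limit of $e(\vQ)\,dx$ does not charge $\partial B$.

Write $\vV'=\vQ_*(\vn')$ in $B$. Lemma \ref{lem:layer} gives $X_\delta=\emptyset$ and directors $\vn_0$ that are bounded in $H^1(\partial B)$. With a suitable choice of sign, they converge in $L^2(\partial B)$ to the trace of $\vn'$. We extend $\vn_0$ along rays and join it to $\vn'$, by Lemma \ref{lem:glue}, across a layer $A_\lambda$ of fixed thickness $\lambda$. By Poincar\'e's inequality along rays, the upper limit of the energy of this competitor in $A_\lambda$ is at most
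\[
C\lambda+C\int_{A_\lambda}|\nabla\vn'|^2.
\]
We apply \eqref{eqn:compare} and Lemma \ref{lem:interp}(b), and let $\lambda\to0$. Together with weak lower semicontinuity, this gives
\[
\int_BW(\vV,\nabla\vV)\le\liminf_{\delta\to0}\int_BW(\vQ,\nabla\vQ)\le\limsup_{\delta\to0}E[\vQ;B]\le\int_BW(\vV',\nabla\vV').
\]
Hence $\vV$ is minimizing. Choosing $\vV'=\vV$ shows that the elastic energies converge. Expanding the quadratic form, we get $\int_BW(\vQ,\nabla\vQ-\nabla\vV)\to0$, and (W) yields strong convergence.
\end{proof}

In the Dirichlet problem, the limit can be read off from the data.

\begin{cor}[minimal connection]\label{cor:dirichlet}
Let $\Om\ni0$ be convex and let $X\subset\partial\Om$ be finite. Let $\vu_0:\partial\Om\setminus X\to\cN$ be odd around each point of $X$, with $|\nabla\vu_0|\lesssim\dist(\cdot,X)^{-1}$. In both continuous models, the least energy with boundary values $\varphi_X\vu_0$ is
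\[
\big(\tau\,\ell(X)+o(1)\big)\,|\log\eps|.
\]
\end{cor}
\begin{proof}
We have $\Theta(\varphi_X\vu_0)\lesssim L$. The odd faces in Lemma \ref{lem:layer} accumulate only at $X$, and their number near each point of $X$ is odd. Proposition \ref{prop:extension} thus gives the upper bound.

For the lower bound, we extend both a minimizer and the field $\vQ'$ constantly along rays to $(1+s)\Om$. This costs $O(sL)$. As in Step 2 above, the limits of their defect polygons are cycles that agree outside $\overline\Om$, and the second one equals $T$ in $\overline\Om$. The restriction of the first to $\overline\Om$ therefore has boundary $X$, and its length is at least $\ell(X)$. We apply Proposition \ref{prop:liminf} in $(1+s)\Om$ and let $s\to0$.
\end{proof}

\begin{remark}[under-resolved meshes]
If $h\gg\eps$, the discrete energy of a line is $\tau|\log h|$ per unit length to leading order, instead of $\tau|\log\eps|$. Theorem \ref{thm:min} shows that the limiting lines nevertheless obey the same law, with no preference for the directions of the mesh.
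\end{remark}

\section{Conclusions}\label{sec:conclusion}

We identified the leading order energy of line defects in three dimensions, for arbitrary coercive and frame-indifferent elastic energies. It is a constant multiple of their length. The constant is the same for the Landau - de Gennes model, for the uniaxially constrained model, and for its finite element discretization. The defect lines of local minimizers become straight, and the director away from them minimizes the Oseen-Frank energy with the given constants.

The results concern the logarithmic order only. The core energies of the three models, which enter at the next order, need not agree. For unequal constants we have no closed formula for $\tau$ in general, and we do not know whether the cell problem favors profiles that vary along the line.

\end{document}
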